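\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hb}{\hat\beta}
\newcommand{\K}{\mathcal{K}}

\title[ ]{The absolutely continuous spectrum of the surface Maryland model in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Laplacian on $\Z^{d+1}$ and on $\Z^d\times\Z_+$ with the surface potential $\lambda\delta(x)\tan\pi(\alpha\cdot n+\theta)$. For $d=1$, Liu proved that the spectral measures are zero-dimensional outside the spectrum of the Laplacian, and absolutely continuous spectrum was expected to be absent there for every $d$. We disprove this for every $d\ge2$. There are rationally independent $\alpha$ for which the whole real line is purely absolutely continuous spectrum for all $\lambda\neq0$ and all $\theta$, and others for which a mobility edge lies at any prescribed energy outside the free spectrum. We also determine, for every $d$, exactly which $\alpha$ satisfy the conclusion of Liu's theorem. The exceptional frequencies form a set of Hausdorff dimension $d-2$.
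\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge1$ and $\Z_+=\{0,1,2,\dots\}$. Let $H_0$ be the nearest neighbour Laplacian (the adjacency operator) on $\ell^2(\Z^d\times\Z)$, and $H_0^+$ the one on $\ell^2(\Z^d\times\Z_+)$. Writing lattice points as $(n,x)$ with $n\in\Z^d$, the two versions of the surface Maryland model are
\begin{align*}
H_{\lambda,\alpha,\theta}&=H_0+\lambda\delta(x)\tan\pi(\alpha\cdot n+\theta),\\
H^+_{\lambda,\alpha,\theta}&=H_0^++\lambda\delta(x)\tan\pi(\alpha\cdot n+\theta).
\end{align*}
Throughout, $\lambda\ne0$, the frequency $\alpha\in\R^d$ is rationally independent ($k\cdot\alpha\notin\Z$ for $k\in\Z^d\setminus\{0\}$), and $\theta\notin\frac12+\alpha\cdot\Z^d+\Z$. \emph{Every statement below holds for both operators and for all such $\lambda$ and $\theta$.} We let $H$ stand for either operator, and $\mu$ for the spectral measure of any of the vectors $\delta_{(n,0)}$. Both free operators have spectrum $[-c_d,c_d]$, where $c_d=2d+2$. Outside this interval the measures $\mu$ determine the spectral type (see \S2).

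The following results are known.

\begin{theorem}[\cite{BBP,JM,Liu}]\label{known1}
$\sigma(H)=\R$, and the spectrum is purely absolutely continuous on $(-c_d,c_d)$.
\end{theorem}

\begin{theorem}\label{known2}
On $\R\setminus[-c_d,c_d]$, the spectrum is pure point if $\alpha$ is Diophantine \cite{KP}, and the spectral measures have Hausdorff dimension zero for every $\alpha$ if $d=1$ \cite{Liu}.
\end{theorem}

Liu \cite{Liu} records the conjecture that, for every $d$, there is no absolutely continuous spectrum outside $[-c_d,c_d]$. Our first result is that it fails in all the remaining dimensions.

\begin{theorem}\label{ThA}
Let $d\ge2$ and $c_d<E_*\le\infty$. There is a dense set of frequencies $\alpha$, of Hausdorff dimension $d-2$, for which the spectrum is purely absolutely continuous on $(-E_*,E_*)$ and purely singular continuous on the rest of $\R$.

The set of all $\alpha$ with $\sigma_{ac}(H)\ne[-c_d,c_d]$ for some $\lambda,\theta$ has Hausdorff dimension exactly $d-2$.
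\end{theorem}

In particular, the case $E_*=\infty$ gives purely absolutely continuous spectrum on the whole line, at every coupling.

We now describe the arithmetic behind this. Put $|k|=\max_j|k_j|$, $\|x\|=\operatorname{dist}(x,\Z)$, $\Delta_\alpha(N)=\min_{0<|k|\le N}\|k\cdot\alpha\|$, and
\[
\beta(\alpha)=\limsup_{N\to\infty}\frac{-\ln\Delta_\alpha(N)}{N},\qquad
\hb=\hb(\alpha)=\liminf_{N\to\infty}\frac{-\ln\Delta_\alpha(N)}{N}.
\]
For $d=1$, $\beta$ is the usual Liouville exponent, while $\hb$ always vanishes (see \eqref{cf}). It is $\hb$ that matters here. It is to be compared with
\[
\gamma(E)=\operatorname{arccosh}\frac{|E|-2d}{2},\qquad |E|>c_d .
\]

\begin{theorem}\label{ThB}
Let $d\ge1$, let $\alpha$ be any frequency, and let $I\subset\R\setminus[-c_d,c_d]$ be a compact interval.
\begin{enumerate}
\item On $I$, the measure $\mu$ is carried by a set of Hausdorff dimension at most $d\hb/\min_I\gamma$.
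\item If $\hb>0$, then $H$ has no eigenvalues, and there are $C,\kappa>0$ such that $\mu(J)\le C|J|^\kappa$ for all intervals $J\subset I$.
\end{enumerate}
Thus the spectral measures are zero-dimensional outside $[-c_d,c_d]$ if and only if $\hb(\alpha)=0$, and in that case $\sigma_{ac}(H)=[-c_d,c_d]$.
\end{theorem}

We can say much more when all small denominators come from the individual coordinates of $\alpha$.

\begin{definition}
The frequency $\alpha$ is \emph{split} if for every $\varepsilon>0$ there is $c>0$ such that
\[
\|k\cdot\alpha\|\ge ce^{-\varepsilon|k|}\max_j\|k_j\alpha_j\|\qquad\text{for all }k\in\Z^d .
\]
\end{definition}

\begin{theorem}\label{ThC}
Let $\alpha$ be split with $\hb>0$, and put $E_*=2d+2\cosh\hb\in(c_d,\infty]$.
\begin{enumerate}
\item The spectrum is purely absolutely continuous on $(-E_*,E_*)$.
\item Suppose also that $\beta(\alpha_j)>0$ for at most two indices $j$, which is automatic for $d=2$. Then the rest of the spectrum is purely singular continuous, and $\mu$ has Hausdorff dimension $\hb/\gamma(E)$ at $E$. That is, on a compact interval $I\subset\{|E|>E_*\}$ it is carried by a set of dimension at most $\max_I\hb/\gamma$ and vanishes on sets of dimension less than $\min_I\hb/\gamma$.
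\end{enumerate}
\end{theorem}

\begin{remark}
For split $\alpha$, Theorems \ref{ThB} and \ref{ThC} show that $\sigma_{ac}(H)\neq[-c_d,c_d]$ if and only if $\hb>0$, and that $\sigma_{ac}(H)=\R$ if and only if $\hb=\infty$. For general $\alpha$ we prove the two ``only if'' statements. We do not know whether their converses hold without the split condition. Nor do we locate the mobility edge when more than two coordinates have $\beta(\alpha_j)>0$.
\end{remark}

The reduction of the model to a weighted shift on $\T^d$ is due to Khoruzhenko and Pastur \cite{KP}, following \cite{FP,Simon}, and the resolvent series we use is that of Bentosela, Briet and Pastur \cite{BBP}. Iterating the equation for a generalized eigenfunction, as we do in Lemma \ref{upper}, is the method of \cite{JL,Liu}.

Frequencies whose coordinates have alternating denominators were introduced by Yoccoz \cite{Y}. Fayad \cite{F} used the resulting stretch of Birkhoff sums to construct analytic mixing flows. Abdedou, Fayad and Kessi \cite{AFK} obtained Lebesgue spectrum in this way, using four frequencies, a specially chosen lacunary function, and three simultaneous directions of stretch to make the correlations square summable. Here the function is dictated by the operator, and for $d=2$ only one direction is available at a time. We deal with the first point by a positivity property of partial Fourier coefficients, and with the second by summing the exceptional sets in $L^1$.

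The reduction is carried out in \S2. Theorems \ref{ThB}, \ref{ThC} and \ref{ThA} are proved in \S3, \S4 and \S5 respectively.

\section{Green function and the reduced problem}

We have $H_{\lambda,\alpha,\theta}=H_{-\lambda,-\alpha,-\theta}$, and multiplication by $(-1)^{n_1+\dots+n_d+x}$ conjugates $H_{\lambda,\alpha,\theta}$ to $-H_{-\lambda,\alpha,\theta}$. So we may assume $\lambda>0$ and consider only energies $E\ge c_d$. On the orthogonal complement of the reducing subspace generated by the vectors $\delta_{(n,0)}$, the operator $H$ agrees with the free operator. A translation in $n$ only changes $\theta$. It therefore suffices to study the measure $\mu$ of $\delta_{(0,0)}$.

Write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$. We identify a sequence $u$ on the surface $\{x=0\}$ with $\sum_nu_ne(-n\cdot y)$, $y\in\T^d$. For $\chi\in L^2(\T^d)$, let $\mu_\chi$ be the spectral measure of the corresponding surface vector. Then $\mu=\mu_1$, and in total variation
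\begin{equation}\label{TV}
\|\mu-\mu_\chi\|_{TV}\le2\|1-\chi\|_{L^2}\qquad\text{if }0\le\chi\le1 .
\end{equation}

For $w\notin[-2,2]$ write $w=\varrho+\varrho^{-1}$ with $|\varrho|>1$. Put $m(w)=\varrho-\varrho^{-1}$ for the full space and $m(w)=\varrho$ for the half space. Set
\[
\Phi(y)=\sum_{j=1}^d2\cos2\pi y_j,\qquad f(w)=\frac1\pi\arctan\frac{\lambda}{m(w)},
\]
\[
m_z(y)=m(z-\Phi(y)),\qquad \zeta_z(y)=f(z-\Phi(y)).
\]
The function $f$ is analytic for $\Re w>2$, and on $(2,\infty)$ it is real with $f'<0$. The functions $m_z$ and $\zeta_z$ are defined for $\Re z>c_d$, and by continuity for $z=c_d$. Let
\[
\theta'=\theta+\tfrac12,\qquad S_n\zeta(y)=\sum_{l=0}^{n-1}\zeta(y+l\alpha).
\]

The next lemma is essentially contained in \cite{KP,BBP,Liu}. We include the computation.

\begin{lemma}\label{reduce}
{\rm(i)} If $\chi$ is real, $\Re z>c_d$ and $\Im z>0$, then $\int(E-z)^{-1}d\mu_\chi(E)=\sum_{n\ge0}F_n(z)$, where $F_0(z)=-\int\chi^2(i\lambda+m_z)^{-1}dy$ and, for $n\ge1$,
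\begin{equation}\label{Fn}
F_n(z)=-2i\lambda\,e(-n\theta')\int_{\T^d}\frac{\chi(y)\chi(y+n\alpha)\,e(-S_n\zeta_z(y))}{(i\lambda-m_z(y))(i\lambda+m_z(y+n\alpha))}\,dy .
\end{equation}
{\rm(ii)} If $E>c_d$ and $H\psi=E\psi$ has a nonzero polynomially bounded solution, there is a nonzero distribution $h$ on $\T^d$ with
\begin{equation}\label{coh}
h(y)=e(-n\theta'-S_n\zeta_E(y))\,h(y+n\alpha),\qquad n\ge0 .
\end{equation}
If $c_d$ is an eigenvalue, the same holds for $E=c_d$ with $h\in L^2(\T^d)$.
\end{lemma}

\begin{proof}
The compression of the free resolvent to the surface is multiplication by $-1/m_z$. So if $(H-z)\psi=\chi$ is a surface vector and $u=\psi(\cdot,0)$, then
\begin{equation}\label{surf}
(\lambda v-m_z)u=\chi ,
\end{equation}
where $v$ is multiplication by $\tan\pi(\alpha\cdot n+\theta)$. Let $U$ be multiplication by $e(-\alpha\cdot n-\theta)$. Then $Uu(y)=e(-\theta)u(y+\alpha)$ and $(1+U)v=-i(1-U)$. Put
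\[
a=\frac1{i\lambda+m_z},\qquad b=\frac{i\lambda-m_z}{i\lambda+m_z}=-e(-\zeta_z).
\]
Applying $1+U$ to \eqref{surf} gives $(1-Ub)a^{-1}u=-(1+U)\chi$. If $\Im z>0$, then $\Im m_z>0$ and $\sup|b|<1$. Since $1+U=(1-Ub)+2i\lambda Ua$, we obtain
\[
u=-a\chi-2i\lambda\sum_{n\ge1}a(Ub)^{n-1}Ua\chi ,
\]
which is (i).

For $E>c_d$ the free resolvent has an exponentially decaying kernel. Hence a polynomially bounded solution is determined by $u$, and \eqref{surf} holds with $\chi=0$. For an eigenvector at $E=c_d$, the Fourier transform in $n$ is $u(y)\varrho^{-|x|}$ for a.e.\ $y$, with $\varrho+\varrho^{-1}=c_d-\Phi(y)$, and the same conclusions follow. In both cases $h=ba^{-1}u\neq0$ satisfies $h=bUh$. Iteration gives \eqref{coh}.
\end{proof}

From now on $I\subset(c_d,\infty)$ is a compact interval, and $\gamma_\pm$ are numbers with $0<\gamma_-<\gamma(E)<\gamma_+$ on $I$. Positive constants $c,C$ are uniform in $E\in I$. We write $\zeta_E=\sum_k\hat\zeta_E(k)e(k\cdot y)$. Having singled out a coordinate $y_j$, we also write $\zeta_E=\sum_{\ell}\zeta_{E,\ell}(y')e(\ell y_j)$, where $y'$ denotes the other coordinates.

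\begin{lemma}\label{coef}
For $E\in I$ the following hold.
\begin{enumerate}
\item[(a)] $|\hat\zeta_E(k)|\le Ce^{-\gamma_-|k|}$ and $|\zeta_{E,\ell}(y')|\le Ce^{-\gamma_-|\ell|}$.
\item[(b)] There is $A>\gamma_-$ such that $\hat\zeta_E(k)\ge e^{-A|k|}$ for large $|k|$.
\item[(c)] For large $\ell$, we have $\zeta_{E,\ell}(y')=\zeta_{E,-\ell}(y')>0$ for all $y'$, and $\zeta_{E,\ell}(y')\ge ce^{-\gamma_+\ell}$ for $y'$ in a fixed neighbourhood of $0$.
\end{enumerate}
If $d\ge2$, the function $\zeta_{c_d}$ is Lipschitz, its second derivatives are in $L^1$, and $|\hat\zeta_{c_d}(k)|\asymp|k|^{-d-1}$ for large $|k|$.
\end{lemma}

The proof is in the Appendix. The Fourier coefficients of $S_n\zeta$ are $\hat\zeta(k)D_n(k)$, where $D_n(k)=\sum_{l=0}^{n-1}e(lk\cdot\alpha)$. We will often use the bounds
\begin{equation}\label{Dn}
|D_n(k)|\le\min\Big\{n,\frac{2\|nk\cdot\alpha\|}{\|k\cdot\alpha\|}\Big\},\qquad
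|D_n(k)|\ge\frac n2\quad\text{if }n\|k\cdot\alpha\|\le\frac12 .
\end{equation}
Since $f'<0$, for $z=E+i\sigma$ with $E\in I$ and small $\sigma\ge0$ we have
\begin{equation}\label{mono}
\Re\,\partial_z\zeta_z\le-c,\qquad |e(-S_n\zeta_z)|\le e^{-cn\sigma}.
\end{equation}

\begin{lemma}\label{FT}
Let $\varphi$ be smooth and supported in $I$. There are $C,C_0$ such that for all $0\le\chi\le1$ and $|t|\ge C_0$,
\[
\Big|\int e^{-itE}\varphi(E)\,d\mu_\chi(E)\Big|\le Ct^{-2}+C\sum_{|t|/C_0\le n\le C_0|t|}\ \sup_{E\in I}|F_n(E)| .
\]
\end{lemma}

\begin{proof}
By Stone's formula the integral equals
\[
\lim_{\sigma\downarrow0}\frac1\pi\sum_{n\ge0}\int e^{-itE}\varphi(E)\,\Im F_n(E+i\sigma)\,dE .
\]
Insert \eqref{Fn} and fix $y$. The phases that occur are $2\pi S_n\zeta_{E+i\sigma}(y)\pm tE$. If $C_0$ is large and $n\notin[|t|/C_0,C_0|t|]$, then by \eqref{mono} their first derivatives in $E$ have modulus at least $c(n+|t|)$. Their higher derivatives are $O(n)$, and the amplitudes have bounded derivatives in $E$. Three integrations by parts bound such a term by $C(n+|t|)^{-3}$, uniformly in $\sigma$. In the finitely many remaining terms let $\sigma\to0$.
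\end{proof}

\section{The spectral measures for all frequencies}

We begin with the upper bound on the dimension. By Sch'nol's theorem \cite{Ber}, $\mu$ is carried by the set of $E$ for which $H\psi=E\psi$ has a nonzero polynomially bounded solution.

\begin{lemma}\label{upper}
Let $B\ge0$. Suppose that for every $\delta>0$ there are arbitrarily large $N$, and numbers $r_1,\dots,r_d\in(0,1]$ depending on $N$, such that
\[
\prod_jr_j\ge e^{-(B+\delta)N},\qquad \|k\cdot\alpha\|\ge e^{-\delta N}\max_{j:\,k_j\ne0}r_j\quad\text{for }0<|k|\le N .
\]
Then on $I$ the measure $\mu$ is carried by a set of Hausdorff dimension at most $B/\min_I\gamma$.
\end{lemma}

\begin{proof}
Fix $\delta<\gamma_-$ and let $N\to\infty$ along the given sequence. Put $T=e^{(\gamma_--\delta)N}$ and
\[
\mathcal R=\{0\le n\le T:\ \|n\alpha_j\|\le e^{-2\delta N}r_j\text{ for all }j\}.
\]
By the pigeonhole principle, $T/\#\mathcal R\le Ce^{(B+(2d+1)\delta)N}$. For $n\in\mathcal R$ and $0<|k|\le N$ we have $\|nk\cdot\alpha\|\le dNe^{-\delta N}\|k\cdot\alpha\|$. By \eqref{Dn} and Lemma \ref{coef}(a), for each $p$,
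\[
\|S_n\zeta_E-n\hat\zeta_E(0)\|_{C^p}\le C_pNe^{-\delta N}+C_pT\sum_{|k|>N}|k|^pe^{-\gamma_-|k|}\longrightarrow0 .
\]
Also $n\alpha\to0$ in $\T^d$. Both limits are uniform in $n\in\mathcal R$.

Let $X$ be the set of $E\in I$ with a nonzero polynomially bounded solution, and put $\xi(E)=\theta'+\hat\zeta_E(0)$. For $E\in X$, pair \eqref{coh} with a test function on which $h$ does not vanish. This gives $e(n\xi(E))\to1$ uniformly in $n\in\mathcal R$. So for all large $N$ in the sequence, $\xi(E)$ lies in
\[
Y_N=\{\xi\in\T:|Q(\xi)|\ge\tfrac12\#\mathcal R\},\qquad Q(\xi)=\sum_{n\in\mathcal R}e(n\xi).
\]
Since $|Q'|\le2\pi T\#\mathcal R$, we have $|Q|\ge\frac14\#\mathcal R$ on the $(8\pi T)^{-1}$-neighbourhood of $Y_N$. By Parseval's identity this neighbourhood has measure at most $16/\#\mathcal R$. Hence $Y_N$ is covered by $CT/\#\mathcal R$ intervals of length $1/T$. As $\xi'(E)\le-c$, it follows that
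\[
\dim_HX\le\frac{B+(2d+1)\delta}{\gamma_--\delta}.
\]
Let $\delta\to0$ and $\gamma_-\to\min_I\gamma$.
\end{proof}

For the lower bound we need scales at which resonant and nonresonant vectors are well separated.

\begin{lemma}\label{gap}
Let $0<\beta_0<\hb$ and $L\ge4$. For every large $s$ there is $t\in[L^{-2d-1}s,s/L]$ such that the set
\[
\K=\{k\in\Z^d:\ 0<|k|\le s^5,\ \|k\cdot\alpha\|\le e^{-t}\}
\]
has the following properties. Every $k\in\K$ satisfies $\|k\cdot\alpha\|\le e^{-Lt}$. The number $M=\min_{k\in\K}|k|$ is at most $2t/\beta_0$ and tends to infinity with $s$. Distinct points of $\K$ are at distance at least $M$.
\end{lemma}

\begin{proof}
Suppose the first property fails for each $t_i=L^{-2i-1}s$, $0\le i\le d$. Then there are $k^0,\dots,k^d$ with $|k^i|\le s^5$ and $\epsilon_i=\|k^i\cdot\alpha\|\in(e^{-Lt_i},e^{-t_i}]$. In particular $\epsilon_{i'}\le e^{-cs}\epsilon_i$ for $i'<i$. By Cramer's rule there is a nontrivial integer relation $\sum a_ik^i=0$ with $|a_i|\le Cs^{5d}$. Let $i$ be the largest index with $a_i\ne0$. Since $|a_i|\epsilon_i<\frac12$,
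\[
\epsilon_i\le\|a_ik^i\cdot\alpha\|\le\sum_{i'<i}|a_{i'}|\epsilon_{i'}\le Cs^{5d}e^{-cs}\epsilon_i ,
\]
which is impossible for large $s$.

Next, $\Delta_\alpha(\lceil t/\beta_0\rceil)\le e^{-t}$ for large $t$, so $\K$ is nonempty and $M\le2t/\beta_0$. Rational independence gives $M\to\infty$. Finally, if two points of $\K$ were at distance less than $M$, their difference would lie in $\K$, because $2e^{-Lt}\le e^{-t}$. This contradicts the definition of $M$.
\end{proof}

\begin{lemma}\label{holder}
If $\hb>0$, then $\mu(J)\le C|J|^\kappa$ for some $\kappa>0$ and all intervals $J\subset I$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{gap} with $L=4+8A/\beta_0$ and $s=\ln(1/|J|)$, where $J$ is short. Let $E$ be the centre of $J$. Put $\Gamma=4A/\gamma_-$ and $\K_0=\{k\in\K:|k|\le\Gamma M\}$. By the separation property, $\#\K_0\le p:=\lfloor(2\Gamma+1)^d\rfloor$.

Let $e^{Lt/2}\le n\le\frac12e^{Lt}$, and write $S_n\zeta_E=n\hat\zeta_E(0)+P+R$, where $P$ collects the modes in $\K_0$. Let $B$ be the largest modulus of a Fourier coefficient of $P$. By \eqref{Dn}, Lemma \ref{coef} and the choice of $L$,
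\begin{gather*}
B\ge\tfrac12ne^{-AM}\ge\tfrac12n^{1/2},\\
\|R\|_{C^{p+1}}\le C\big(e^t+ne^{-\gamma_-\Gamma M/2}\big)\le Cne^{-2AM}\le CBe^{-AM}.
\end{gather*}

Take $u=(1,N,\dots,N^{d-1})$ with $N=\lceil2\Gamma M\rceil+1$. The numbers $k\cdot u$, $k\in\K_0$, are distinct nonzero integers of size $O(M^d)$. The Vandermonde matrix $((k\cdot u)^r)$, $k\in\K_0$, $1\le r\le\#\K_0$, is an invertible integer matrix. So the entries of its inverse are at most $M^C$. Therefore, for every $y$ and $\tau$, the function $\Theta(\tau)=S_n\zeta_E(y+\tau u)$ satisfies
\[
\max_{1\le r\le p}|\Theta^{(r)}(\tau)|\ge M^{-C}B,\qquad \max_{1\le r\le p+1}|\Theta^{(r)}(\tau)|\le M^CB .
\]
Thus $[0,1]$ splits into at most $M^C$ intervals, on each of which $|\Theta^{(r)}|\ge\frac12M^{-C}B$ for one $r\le p$. For $r=1$ we integrate by parts. For $r\ge2$ we use van der Corput's lemma \cite[Ch.~VIII]{Stein}: if $|\Theta^{(r)}|\ge\Lambda$ on an interval, then $|\int e(-\Theta)g|\le C_r\Lambda^{-1/r}(\sup|g|+\int|g'|)$ there. Averaging over $y$ and using $M\le C\ln n$, we get
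\[
\Big|\int_{\T^d}e(-S_n\zeta_E)\,g\,dy\Big|\le M^CB^{-1/p}\|g\|_{C^1}\le Cn^{-\kappa_0}\|g\|_{C^1},\qquad\kappa_0=\frac1{3p}.
\]

Now take $\chi=1$, $\sigma=e^{-3Lt/4}$ and $z=E+i\sigma$. By \eqref{mono}, the function $e(S_n\zeta_E-S_n\zeta_z)$ has $C^1$ norm at most $C(1+n\sigma)e^{-cn\sigma}$. So, with a smaller $c$, we have $|F_n(z)|\le Cn^{-\kappa_0}e^{-cn\sigma}$ for $n$ in the above range, and $|F_n(z)|\le Ce^{-cn\sigma}$ for all $n$. Hence
\[
\mu([E-\sigma,E+\sigma])\le2\sigma\sum_{n\ge0}|F_n(z)|\le C\sigma\big(\sigma^{-2/3}+\sigma^{\kappa_0-1}\big)\le C\sigma^{\kappa_0}.
\]
The range of $t$ gives $|J|\le\sigma\le|J|^c$, which completes the proof.
\end{proof}

\begin{lemma}\label{edge}
If $\hb>0$, then $c_d$ is not an eigenvalue.
\end{lemma}

\begin{proof}
Here $d\ge2$. Suppose that $c_d$ is an eigenvalue. By \eqref{coh} and ergodicity, $|h|$ is a nonzero constant. Apply Lemma \ref{gap} with $L=4$. By minimality we can choose $n=n(s)\in[e^{2t},\frac12e^{4t}]$ so that $n\alpha\to0$ in $\T^d$ as $s\to\infty$. Put $\Theta=S_n\zeta_{c_d}$. By \eqref{coh},
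\begin{equation}\label{rigid}
\|e(-\Theta)-e(n\theta')\|_{L^2}\to0 .
\end{equation}

Let $B=nM^{-d}$. The Fourier coefficient of $\nabla\Theta$ at a shortest vector of $\K$ has size at least $cB$, so $\|\nabla\Theta\|_{L^2}\ge cB$. To bound the $\ell^{4/3}$ norm of all the coefficients, we treat separately the $M$-separated set $\K$, the other $k$ with $|k|\le s^5$, and $|k|>s^5$. The Hausdorff--Young inequality then gives
\[
\|\nabla\Theta\|_{L^4}\le C\big(nM^{-d}+e^t+ns^{-5d/4}\big)\le CB .
\]
By the Paley--Zygmund inequality, $|\nabla\Theta|\ge c_1B$ on a set of measure at least $c_1$, where $c_1>0$ is independent of $s$.

Let $g:\R^d\to[0,1]$ be smooth, zero near the origin and equal to $1$ outside the ball of radius $c_1$. Put $w=g(\nabla\Theta/B)$, so that $\int w\ge c_1$. Integration by parts gives
\[
\Big|\int e(-\Theta)w\Big|\le\int\Big|\operatorname{div}\frac{w\nabla\Theta}{|\nabla\Theta|^2}\Big|\le\frac{C\|\nabla^2\Theta\|_{L^1}}{B^2}\le\frac{CM^{2d}}n\to0 .
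\]
This contradicts \eqref{rigid}.
\end{proof}

\noindent{\bf The proof of Theorem \ref{ThB}}
\begin{proof}
Part (1) is trivial if $\hb=\infty$. Otherwise apply Lemma \ref{upper} with $r_j=\Delta_\alpha(N)$ and $B=d\hb$. Part (2) follows from Lemmas \ref{holder} and \ref{edge} and Theorem \ref{known1}. Together with Theorem \ref{known1}, the two parts imply the last assertion.
\end{proof}

\section{The spectral measures for split frequencies}

We recall that if $q'$ is a continued fraction denominator of an irrational number $a$, then
\begin{equation}\label{cf}
\|qa\|\ge\frac1{2q'}\qquad\text{for }1\le q<q' .
\end{equation}

Let $\alpha$ be split. Let $q_1<q_2<\cdots$ be the integers $N$ at which $\min_j\Delta_{\alpha_j}(N)$ takes a new value, and write that value as $\epsilon_\nu=\|q_\nu\alpha_{j_\nu}\|$. Each $q_\nu$ is a continued fraction denominator of $\alpha_{j_\nu}$. Hence $q_\nu$ is coprime to the integer nearest to $q_\nu\alpha_{j_\nu}$, and $\sum_\nu q_\nu^{-1/2}<\infty$. The split condition says that $\Delta_\alpha(N)$ and $\min_j\Delta_{\alpha_j}(N)$ agree up to a factor $e^{o(N)}$. Therefore
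\begin{equation}\label{rec}
\hb=\liminf_{\nu\to\infty}\frac{-\ln\epsilon_\nu}{q_{\nu+1}} .
\end{equation}

Fix a smooth $\eta:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Set
\[
\chi_\nu(y)=\eta(q_\nu\sin2\pi q_\nu y_{j_\nu}),\qquad\text{so that}\qquad\|1-\chi_\nu\|_{L^2}\le Cq_\nu^{-1/2}.
\]
The main estimate is that this one cutoff gives fast Fourier decay over a long range of times.

\begin{lemma}\label{stage}
Let $0<\beta_0<\hb$, $E_0>c_d$ and $\gamma_0>\gamma(E_0)$. Put $t_\nu=e^{\gamma_0q_\nu}$ and $T_\nu=e^{\beta_0q_{\nu+1}}$. Let $I$ be a small enough interval centred at $E_0$, and let $\varphi$ be smooth and supported in $I$. Then for all large $\nu$,
\[
\Big|\int e^{-itE}\varphi(E)\,d\mu_\chi(E)\Big|\le Ct^{-2}\qquad\text{for }t_\nu\le|t|\le2T_\nu ,
\]
whenever $\chi=\chi_\nu\tilde\chi$, where $0\le\tilde\chi\le1$ does not depend on $y_{j_\nu}$. The constant $C$ is independent of $\nu$ and $\tilde\chi$.
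\end{lemma}

\begin{proof}
Take $I$ so small that we can choose $\gamma_+<\min\{\gamma_0,2\gamma_-\}$. By Lemma \ref{FT} it suffices to prove $|F_n(E)|\le Cn^{-3}$ for $E\in I$ and $t_\nu/C_0\le n\le2C_0T_\nu$.

Write $j=j_\nu$, $q=q_\nu$, $x=y_j$, and let $\alpha'$ consist of the coordinates of $\alpha$ other than $\alpha_j$. By \eqref{rec} and the range of $n$,
\begin{equation}\label{range}
n\epsilon_\nu\le Ce^{-cq},\qquad e^{\gamma_0q}\le C_0n .
\end{equation}
Fix $y'$. Then
\[
S_n\zeta_E=\sum_{\ell\in\Z}Z_\ell\,e(\ell x),\qquad Z_\ell=\sum_{l=0}^{n-1}\zeta_{E,\ell}(y'+l\alpha')\,e(l\ell\alpha_j).
\]
Put $B=\sum_{l=0}^{n-1}\zeta_{E,q}(y'+l\alpha')$. By Lemma \ref{coef}(c) all terms of this sum are positive. By unique ergodicity, a fixed proportion of them are at least $ce^{-\gamma_+q}$, uniformly in $y'$. With \eqref{range} this gives
\begin{equation}\label{Blow}
B\ge cne^{-\gamma_+q}\ge cn^{1-\gamma_+/\gamma_0}\ge ce^{(\gamma_0-\gamma_+)q}.
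\end{equation}
We compare the coefficients $Z_\ell$ with $B$. Fix $p\ge0$.

Case 1: $\ell=\pm q$. By positivity, $|Z_{\pm q}-B|\le2\pi n\epsilon_\nu B\le CBe^{-cq}$.

Case 2: $q\mid\ell$ and $|\ell|\ge2q$. By Lemma \ref{coef}(a) and \eqref{Blow}, the sum of $|\ell|^p|Z_\ell|$ over these $\ell$ is at most $C_pq^pne^{-2\gamma_-q}\le C_pBe^{-cq}$.

Case 3: $q\nmid\ell$ and $|\ell|\le n$. Here $\|\ell\alpha_j\|\ge(1-n\epsilon_\nu)/q\ge1/(2q)$. Since $\alpha$ is split, $\|k\cdot\alpha\|\ge cq^{-1}e^{-\gamma_-|k|/2}$ for every $k$ with $k_j=\ell$. By \eqref{Dn}, the sum of $|\ell|^p|Z_\ell|$ over these $\ell$ is at most
\[
Cq\sum_k|k|^p|\hat\zeta_E(k)|e^{\gamma_-|k|/2}\le C_pq\le C_pBe^{-cq}.
\]

Case 4: $|\ell|>n$. The sum is at most $Cn\sum_{|\ell|>n}|\ell|^pe^{-\gamma_-|\ell|}\le C_p\le C_pBe^{-cq}$.

Altogether,
\[
S_n\zeta_E=Z_0+2B\cos2\pi qx+R(x),\qquad\|R\|_{C^p}\le C_pBe^{-cq}.
\]
On the support of $\chi_\nu$ we have $|\sin2\pi qx|\ge1/q$. So there $|\partial_xS_n\zeta_E|\ge B$ and $|\partial_x^pS_n\zeta_E|\le C_pq^pB$. The $p$-th derivative in $x$ of the amplitude in \eqref{Fn} is $O(q^{2p})$, and no derivative falls on $\tilde\chi$. Integrating by parts $p$ times in $x$ bounds the $x$-integral by $C_p(q^2/B)^p$. Since $q\le C\ln n$, \eqref{Blow} shows that this is at most $Cn^{-3}$ for a large fixed $p$. Integration in $y'$ completes the proof.
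\end{proof}

Let $W$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $W_T(E)=TW(TE)$. Below, $\varphi$ is as in Lemma \ref{stage}, with $0\le\varphi\le1$ and $\varphi=1$ near $E_0$.

\medskip
\noindent{\bf The proof of Theorem \ref{ThC}}
\begin{proof}
(1) Let $c_d<E_0<E_*$, that is, $\gamma(E_0)<\hb$. Choose $\gamma_0=\beta_0\in(\gamma(E_0),\hb)$, so that $T_\nu=t_{\nu+1}$. Let $V_\nu=W_{t_{\nu+1}}-W_{t_\nu}$. Its Fourier transform is supported in $t_\nu\le|t|\le2T_\nu$. Write
\[
(\varphi\mu)*V_\nu=(\varphi\mu_{\chi_\nu})*V_\nu+(\varphi(\mu-\mu_{\chi_\nu}))*V_\nu .
\]
By Lemma \ref{stage} and Plancherel's theorem, the first term has $L^2$ norm at most $Ct_\nu^{-3/2}$. By \eqref{TV}, the second has $L^1$ norm at most $Cq_\nu^{-1/2}$. Both bounds are summable in $\nu$. Hence $(\varphi\mu)*W_{t_\nu}$ converges in $L^1_{\rm loc}$. It also converges to $\varphi\mu$ as a distribution, so $\varphi\mu$ is absolutely continuous. Theorem \ref{known1} and Lemma \ref{edge} cover the energies in $[-c_d,c_d]$.

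(2) We may assume $\hb<\infty$. By \eqref{rec}, $\epsilon_\nu\le e^{-cq_{\nu+1}}$ for large $\nu$. So for large $\nu$ we have $\beta(\alpha_{j_\nu})>0$, and $j_{\nu+1}\ne j_\nu$ by \eqref{cf}. The indices $j_\nu$ therefore alternate between two values. By \eqref{cf} again, $q_{\nu+2}\ge\frac12e^{cq_{\nu+1}}$. In particular $q_\nu/q_{\nu+1}\to0$.

For the upper bound, take $N=q_{\nu+1}-1$ along a subsequence realizing \eqref{rec}, and $r_j=\Delta_{\alpha_j}(N)$. Then $r_{j_\nu}=\epsilon_\nu$, $r_{j_{\nu+1}}\ge1/(2q_{\nu+1})$, and $r_j=e^{-o(N)}$ for the other $j$. Since $\alpha$ is split, Lemma \ref{upper} applies with $B=\hb$. This gives the upper bound on the dimension, which is less than one for $|E|>E_*$. There are no eigenvalues by Theorem \ref{ThB}, so the spectrum on $\{|E|\ge E_*\}$ is purely singular continuous.

For the lower bound, let $E_0>E_*$, $0<\beta_0<\hb$ and $\gamma_0>\gamma(E_0)$. Put $\kappa=\beta_0/\gamma_0<1$, so that $T_\nu=t_{\nu+1}^\kappa$. Let $\rho_\nu=\varphi\mu_{\chi_\nu\chi_{\nu+1}}$. This is a positive measure of mass at most one, and $\|\varphi\mu-\rho_\nu\|_{TV}\le Cq_\nu^{-1/2}$. Since $j_\nu\ne j_{\nu+1}$, Lemma \ref{stage} gives $|\hat\rho_\nu(t)|\le Ct^{-2}$ for $|t|$ in $[t_\nu,T_\nu]\cup[t_{\nu+1},T_{\nu+1}]$.

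Choose a Schwartz function $\Lambda\ge0$ with $\Lambda\ge1$ on $[-1,1]$ and with Fourier transform supported in $[-1,1]$. Put $\Lambda^r(E)=\Lambda(E/r)$. For an interval $J$ of length at most $r$ we have $\rho_\nu(J)\le\sup\rho_\nu*\Lambda^r$. Taking $r=1/T_\nu$,
\[
\rho_\nu(J)\le\frac C{T_\nu}\int_{|t|\le T_\nu}|\hat\rho_\nu(t)|\,dt\le\frac{Ct_\nu}{T_\nu}\qquad\text{if }|J|\le1/T_\nu .
\]
Hence $|\rho_\nu*W_{t_{\nu+1}}|\le Ct_{\nu+1}t_\nu/T_\nu$. For $r\ge1/T_{\nu+1}$, the decay of $\hat\rho_\nu$ on the second range gives $|(\rho_\nu-\rho_\nu*W_{t_{\nu+1}})*\Lambda^r|\le Cr$. Consequently, if $1/T_{\nu+1}\le|J|\le1/T_\nu$, then
\[
\rho_\nu(J)\le\frac{Ct_\nu}{T_\nu}\min\{1,t_{\nu+1}|J|\}\le Ct_\nu|J|^\kappa\le C_{\kappa'}|J|^{\kappa'}\qquad\text{for each }\kappa'<\kappa .
\]
The last step uses $t_\nu=T_\nu^{o(1)}$.

Let $\dim_HX<\kappa'$. Cover $X$ by intervals $J_i$ of length at most $1/T_{\nu_0}$ with $\sum|J_i|^{\kappa'}\le\varepsilon$, and group them according to the range $(1/T_{\nu+1},1/T_\nu]$ containing their length. Comparing $\varphi\mu$ with $\rho_\nu$ on the union of each group, we get
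\[
(\varphi\mu)(X)\le C\varepsilon+C\sum_{\nu\ge\nu_0}q_\nu^{-1/2}.
\]
So $(\varphi\mu)(X)=0$. Since $\kappa'$ can be arbitrarily close to $\hb/\gamma(E_0)$, a compactness argument gives the lower bound.
\end{proof}

\section{The exceptional frequencies}

The first lemma is a classical type of argument in uniform Diophantine approximation; compare \cite{DFSU}.

\begin{lemma}\label{small}
For $d\ge2$, the set $\{\alpha:\hb(\alpha)>0\}$ has Hausdorff dimension at most $d-2$.
\end{lemma}

\begin{proof}
Let $\hb(\alpha)>c>0$, and let $N$ be large with $\Delta_\alpha(N)<\Delta_\alpha(N-1)$. There are $k,k'$ with $0<|k|<|k'|=N$ and $\|k'\cdot\alpha\|<\|k\cdot\alpha\|\le e^{-cN}$. These vectors are linearly independent. Indeed, otherwise $a'k=ak'$ with integers $0<|a|<|a'|\le N$, and then
\[
|a'|\,\|k\cdot\alpha\|=\|a'k\cdot\alpha\|\le|a|\,\|k'\cdot\alpha\|,
\]
which is false. So for infinitely many $N$, a point $\alpha$ of a given unit cube lies within $N^Ce^{-cN}$ of one of $N^C$ affine subspaces of codimension two. These neighbourhoods are covered by $N^Ce^{c(d-2)N}$ balls of radius $e^{-cN}$. Summing over $N$, and then taking a union over $c=1,\frac12,\frac13,\dots$, proves the lemma.
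\end{proof}

The second lemma is Yoccoz's construction \cite{Y}, with a prescribed growth rate and a coprimality condition.

\begin{lemma}\label{example}
For every $\beta_*\in(0,\infty]$, the split frequencies with $\hb=\beta_*$ are dense in $\R^2$.
\end{lemma}

\begin{proof}
Start from reduced fractions $p_1/q_1$ and $p_2/q_2$ near a given point, where $q_1<q_2$ are large primes. We extend their continued fractions alternately, so that $\alpha_1$ has consecutive denominators $q_1,q_3,\dots$ and $\alpha_2$ has consecutive denominators $q_2,q_4,\dots$.

Suppose $q_\nu$ and $q_{\nu+1}$ are coprime. The possible values of $q_{\nu+2}$ form an arithmetic progression with difference $q_\nu$. Choose the least one with
\[
q_{\nu+2}\ge\exp(\min\{\beta_*,\nu\}\,q_{\nu+1}),\qquad q_{\nu+2}\equiv1\pmod{q_{\nu+1}} .
\]
Then consecutive denominators are coprime and $\ln q_{\nu+2}/q_{\nu+1}\to\beta_*$. Also $\alpha_j$ is within $q_j^{-2}$ of $p_j/q_j$ for $j=1,2$.

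Given a large $k\in\Z^2$, choose $\nu$ with $q_{\nu+1}/(4q_\nu)<|k|\le q_{\nu+2}/(4q_{\nu+1})$. Label the coordinates so that $q_\nu$ belongs to $\alpha_1$.

Case 1: $q_\nu\nmid k_1$ or $q_{\nu+1}\nmid k_2$. Replacing $\alpha_1,\alpha_2$ by their convergents and using coprimality,
\[
\|k\cdot\alpha\|\ge\frac1{q_\nu q_{\nu+1}}-\frac{2|k|}{q_\nu q_{\nu+2}}\ge\frac1{2q_\nu q_{\nu+1}}\ge\frac1{2|k|^2}.
\]

Case 2: $q_\nu\mid k_1$ and $q_{\nu+1}\mid k_2$. If $k_1\ne0$, then
\[
\|k_2\alpha_2\|\le\frac{|k|}{q_{\nu+3}}\le\frac1{4q_{\nu+2}}\le\frac12\|k_1\alpha_1\| .
\]
So $\|k\cdot\alpha\|\ge\frac12\max_j\|k_j\alpha_j\|$, and this is trivially true if $k_1=0$.

Thus $\|k\cdot\alpha\|>0$ for all large $k$, so $\alpha$ is rationally independent, and the two cases show that it is split. Up to a shift of the index, the $q_\nu$ eventually coincide with those of \S4, and $\epsilon_\nu\asymp1/q_{\nu+2}$. By \eqref{rec}, $\hb=\beta_*$.
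\end{proof}

\noindent{\bf The proof of Theorem \ref{ThA}}
\begin{proof}
Define $\beta_*$ by $E_*=2d+2\cosh\beta_*$, and take $(\alpha_1,\alpha_2)$ from Lemma \ref{example}. If $d\ge3$, the Borel--Cantelli lemma shows that for almost every $(\alpha_3,\dots,\alpha_d)$ there is $c>0$ with
\[
\|k\cdot\alpha\|\ge c|k|^{-d-1}\qquad\text{whenever }(k_3,\dots,k_d)\ne0 .
\]
Such an $\alpha$ is split, has $\hb=\beta_*$, and has $\beta(\alpha_j)=0$ for $j\ge3$. So Theorem \ref{ThC} applies to it. These frequencies are dense and form a set of dimension at least $d-2$.

Conversely, by Theorem \ref{ThB}, every $\alpha$ with $\sigma_{ac}(H)\ne[-c_d,c_d]$ has $\hb>0$. Lemma \ref{small} then bounds the dimension by $d-2$.
\end{proof}

\appendix
\section{The proof of Lemma \ref{coef}}

\begin{proof}
If $|\Im y_j|\le\gamma_-/2\pi$ and the other coordinates are real, then
\[
\Re(E-\Phi(y))\ge E-2(d-1)-2\cosh\gamma_->2 .
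\]
Shifting the contour in $y_j$ proves (a).

For $w\notin[-2,2]$, the number $m(w)$ is purely imaginary only if $w$ is. Hence $f$ is analytic outside the union of $[-2,2]$ and a compact segment of $i\R$, and $f(\infty)=0$. By Cauchy's formula,
\[
f(w)=\int_0^\infty e^{-wt}\phi(t)\,dt\quad(\Re w>2),\qquad \phi(t)=\frac1{2\pi i}\oint e^{wt}f(w)\,dw ,
\]
where the contour encloses that set. For small $\delta>0$, collapsing part of the contour onto $[2-\delta,2]$ gives
\[
\phi(t)=-\frac1\pi\int_{2-\delta}^2e^{st}\,\Im f(s+i0)\,ds+O(e^{(2-\delta)t}).
\]
The function $m\mapsto\arctan(\lambda/m)$ continues analytically from $m>m(2)$ to a neighbourhood of $m(2)\in\{0,1\}$. It is real on the real axis and has negative derivative there. Since $\Im m(s+i0)>0$, we have $\Im f(s+i0)<0$ on $(2-\delta,2)$ for small $\delta$. Consequently, for each $\varepsilon\in(0,1)$ there is $t_\varepsilon\geq1$ with
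\[
\phi(t)\ge e^{(2-\varepsilon)t}\qquad\text{for }t\ge t_\varepsilon .
\]

The Fourier coefficients of $e^{2t\cos2\pi x}$ are the modified Bessel functions $I_{|\ell|}(2t)$. For $\ell\ge0$ and $\tau>0$,
\[
\frac{t^\ell}{\ell!}\le I_\ell(2t)\le e^{t^2}\frac{t^\ell}{\ell!},\qquad\int_0^\infty e^{-2t\cosh\tau}I_\ell(2t)\,dt=\frac{e^{-\tau\ell}}{2\sinh\tau}.
\]
Put $N=\sum|k_j|$ and $k!=\prod|k_j|!\le N!$. For large $N$,
\[
\hat\zeta_E(k)=\int_0^\infty\phi(t)e^{-Et}\prod_jI_{|k_j|}(2t)\,dt\ge\frac{N!\,E^{-N-1}-Ct_\varepsilon^N}{k!}\ge\frac12E^{-N-1},
\]
which proves (b).

For (c), the coefficients $\zeta_{E,\ell}$ are real and even in $\ell$ because $\zeta_E$ is real and even in $y_j$. Let $\Phi'(y')=\sum_{i\ne j}2\cos2\pi y_i$, and define $\tau>0$ by $2\cosh\tau=E-\Phi'(y')-2+\varepsilon$. For $\ell\ge0$,
\[
\zeta_{E,\ell}(y')=\int_0^\infty\phi(t)e^{-(E-\Phi'(y'))t}I_\ell(2t)\,dt\ge\frac{e^{-\tau\ell}}{2\sinh\tau}-\frac{Ct_\varepsilon^\ell}{\ell!}.
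\]
The number $\tau$ stays in a compact subset of $(0,\infty)$, so the last term is negligible for large $\ell$, uniformly in $E$ and $y'$. If $\varepsilon$ is small and $y'$ is near $0$, then $\tau<\gamma_+$. This proves (c).

Finally, near $w=2$ the function $f$ is an analytic function of $\sqrt{w-2}$ with nonzero linear term, and $2d-\Phi(y)=4\pi^2|y|_2^2+O(|y|^4)$, where $|y|_2$ is the Euclidean norm. So $\zeta_{c_d}$ is smooth away from $0$. Near $0$ it is the sum of a smooth function, a nonzero multiple of $|y|_2$, and a remainder whose derivatives of order $r$ are $O(|y|^{3-r})$. This gives the stated regularity. The Fourier transform of $|y|_2$ is a nonzero multiple of $|k|_2^{-d-1}$ away from the origin, and the remainder contributes $O(|k|^{-d-3})$. The last assertion follows.
\end{proof}

\end{document}
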